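\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\from}{\colon}
\newcommand{\bdy}{\partial}

\begin{document}

\title{Hyperbolic 3--manifolds are virtually semi-fibered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-volume hyperbolic $3$--manifold has a finite cover that is a union of two twisted $I$--bundles. This answers a question of Agol. The same conclusion holds for mixed $3$--manifolds, and for non-positively curved graph manifolds that are not Seifert fibered. The proof uses separability of products of cosets to find two surfaces that are not joined by any wall, and then runs Agol's fibering argument in a tower of covers that all carry a free involution.
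\end{abstract}

\maketitle

\section{Introduction}

A compact orientable $3$--manifold is called \emph{semi-fibered} if it is the union of two twisted $I$--bundles, glued along their $\bdy I$--bundles. Equivalently, it fibers over an interval with two mirrored endpoints. Such a manifold has a double cover that fibers over the circle, and the deck involution reverses the direction of the circle. By a theorem of Hempel and Jaco \cite[Theorem 11.1]{Hempel}, fibrations and semi-fibrations account for all the non-cyclic, finitely generated, normal subgroups of infinite index in $3$--manifold groups.

Agol \cite{Agol:Haken} and Wise \cite{Wise} proved that every finite-volume hyperbolic $3$--manifold has a finite cover that fibers over the circle. In his ICM address \cite{Agol:ICM}, Agol asked about the other possibility.

\begin{question}[Agol]\label{Q:Agol}
Does every finite-volume hyperbolic $3$--manifold have a semi-fibered finite cover?
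\end{question}

Our main result is that the answer is yes.

\begin{thm}\label{Thm:Main}
Every hyperbolic $3$--manifold of finite volume, closed or cusped, has a finite orientable cover that is semi-fibered.
\end{thm}

The two halves of a semi-fibered manifold are $I$--bundles over surfaces $F/\iota_1$ and $F/\iota_2$, where $\iota_1, \iota_2$ are free, orientation-reversing involutions of the fiber $F$. The fibered double cover has monodromy $\iota_1 \iota_2$. Thus Theorem~\ref{Thm:Main} has the following immediate consequences.

\begin{cor}\label{Cor:Main}
Let $M$ be a hyperbolic $3$--manifold of finite volume. Then
\begin{enumerate}[$(1)$]
\item $M$ is finitely covered by the mapping torus of a pseudo-Anosov map that is a product of two free, orientation-reversing involutions. In particular, this map is conjugate to its inverse.
\item $M$ contains an immersed, $\pi_1$--injective, non-orientable surface of finite type that is geometrically infinite.
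\end{enumerate}
\end{cor}

For comparison with (2), Liu \cite{Liu:Odd} proved that every closed hyperbolic $3$--manifold contains an immersed essential surface of odd Euler characteristic. These non-orientable surfaces are quasi-Fuchsian, so they cannot be leaves of a virtual semi-fibration.

The closest precursor of Theorem~\ref{Thm:Main} is Agol's fibering criterion \cite{Agol:RFRS}. It says that if $\pi_1(M)$ is residually finite rationally solvable (RFRS), then every nonzero class in $H^1(M)$ becomes a limit of fibered classes in a finite cover. A semi-fibration requires a fibered class that lies \emph{exactly} in the $(-1)$--eigenspace of a free involution. The criterion does not provide one: the involution need not lift to an involution of the cover, and the perturbation that makes a class fibered may leave the eigenspace. Indeed, the product of a hyperbolic surface with a circle has an RFRS fundamental group, and has no semi-fibered cover.

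Our method also applies to manifolds with a non-trivial JSJ decomposition.

\begin{thm}\label{Thm:Toroidal}
Let $M$ be a compact, connected, orientable, irreducible $3$--manifold with empty or toroidal boundary, which is neither hyperbolic nor Seifert fibered. If $M$ is a closed graph manifold or a Sol manifold, assume that it admits a metric of non-positive curvature. Then $M$ has a semi-fibered finite cover.
\end{thm}

The curvature hypothesis rules out Sol manifolds. The manifolds in Theorem~\ref{Thm:Toroidal} were shown to be virtually special, hence virtually fibered, by Liu \cite{Liu:Graph} and Przytycki and Wise \cite{PW:Graph, PW:Mixed}.

\subsection{Proof strategy}
Both theorems are deduced from a single criterion. A \emph{faithful wall system} in $M$ is a finite collection of embedded surfaces, allowed to cross one another, such that recording the sequence of walls crossed by a loop embeds $\pi_1(M)$ in a right-angled Artin group. See Definition~\ref{Def:Walls}.

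\begin{thm}\label{Thm:Criterion}
Let $M$ be a compact, connected, orientable, irreducible $3$--manifold with empty or toroidal boundary, equipped with a faithful wall system. Let $S_1, S_2 \subset M$ be disjoint, closed, connected, two-sided surfaces such that
\begin{enumerate}[$(a)$]
\item no wall meets both $S_1$ and $S_2$, and
\item the manifold $V$ obtained by cutting $M$ along $S_1 \cup S_2$ is connected, and is a taut sutured manifold when $R_+$ consists of the two copies of $S_1$ and $R_-$ consists of the two copies of $S_2$.
\end{enumerate}
Then $M$ has a semi-fibered cover of degree $4 \cdot 3^k$, for some $k \geq 0$.
\end{thm}

Note that in (b), \emph{both} sides of $S_1$ belong to $R_+$. This sutured structure does not come from a cohomology class on $M$. It comes from a class on a cover of $M$, which is reversed by a deck involution.

Section~\ref{Sec:Background} reviews wall systems and the inductive step of Agol's fibering argument. The outcome is Lemma~\ref{Lem:Controlled}: one can find a fibered class inside a prescribed family of classes, provided that this family eventually detects every loop in the complement of an initial taut surface. Section~\ref{Sec:Tower} builds a tower of covers with involutions, and shows that the anti-invariant classes form such a family. This is where hypothesis (a) is used.

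Section~\ref{Sec:Separability} uses separability to arrange (a) in a finite cover. When $S_1$ and $S_2$ are incompressible tori, the tautness in (b) is automatic. Thus Theorem~\ref{Thm:Toroidal} is the easier of our two theorems, and we prove it in Section~\ref{Sec:Tori}, along with Theorem~\ref{Thm:Criterion}. In the hyperbolic case, tautness requires one more cover, which is built in Section~\ref{Sec:Hyperbolic}.

\subsection{Covers that preserve an involution}
Our use of coset separability in constructing covers parallels the work of Futer, Hamilton, and Hoffman on geometric triangulations \cite{FHH}. They need covers to which one cusp lifts, and in which the diagonals of a polyhedral decomposition stop returning to the cusp where they started. Some returns are forced by the requirement that the cusp lifts. Their solution is to confine the forced returns first, using separability of double cosets, and then remove the others in further covers that keep the cusp.

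Here, the feature to be kept is an involution, and the returns to be removed are those of a path to a hyperplane that it has already crossed. Again some failures are forced: a loop that is rotated by the involution is invisible to every anti-invariant class. We use separability of triple cosets to confine the problem to loops that cross $S_1 \cup S_2$. Every other loop is then handled by Theorem~\ref{Thm:Tower}. That theorem is an equivariant analogue of Agol's result that right-angled Artin groups are virtually RFRS \cite{Agol:RFRS}, and of its mod $p$ version due to Koberda and Suciu \cite{KS}.

\section{Walls, guts, and semi-fibrations}\label{Sec:Background}

This section sets up notation for right-angled Artin groups and sutured manifolds. Its goal is Lemma~\ref{Lem:Controlled}, which will be our source of fibered classes.

\begin{conv}
The letters $M$ and $N$ denote compact, connected, orientable, irreducible $3$--manifolds whose boundary is empty or a union of tori. We call $M$ \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. Passing to the orientation cover shows that it suffices to prove Theorem~\ref{Thm:Main} for such manifolds. An \emph{elevation} of a connected subset to a cover is a component of its preimage, and a \emph{lift} is an elevation of degree one. Given an involution $g$, a cohomology class $\varphi$ is \emph{anti-invariant} if $g^* \varphi = -\varphi$.
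\end{conv}

\begin{lem}\label{Lem:Semi}
Suppose that $\pi_1(N)$ is not virtually solvable. Let $g$ be a free, orientation-preserving involution of $N$, and let $\varphi \in H^1(N;\Z)$ be an anti-invariant fibered class. Then $N/\langle g \rangle$ is semi-fibered.
\end{lem}

\begin{proof}
The kernel of $\varphi$ is a non-cyclic, finitely generated, normal subgroup of $\pi_1(N/\langle g \rangle)$. The quotient contains $\Z$ with index two, and the other coset acts on $\Z$ by $-1$. Thus the quotient is the infinite dihedral group. By \cite[Theorem 11.1]{Hempel}, the manifold $N/\langle g \rangle$ is either fibered or semi-fibered, with $\ker \varphi$ of finite index in the fiber group. The first case would give a surjection from the infinite dihedral group to $\Z$, which is impossible.
\end{proof}

\begin{define}\label{Def:RAAG}
Let $\Lambda$ be a finite simplicial graph. The \emph{right-angled Artin group} $A = A(\Lambda)$ has one generator for each vertex, with the relations that adjacent vertices commute. The set of neighbors of a vertex $s$ is denoted $\lk(s)$; note that $s \notin \lk(s)$. A set $J$ of vertices generates a \emph{standard subgroup} $A_J$.

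A word is \emph{reduced} if it has minimal length among the words representing the same element. In a reduced word, every subword of the form $s^{\pm 1} w s^{\mp 1}$ contains a letter outside $\lk(s) \cup \{s\}$.

The \emph{Salvetti complex} $X = X(\Lambda)$ is the union of those coordinate subtori of a product of circles, one for each vertex, that correspond to complete subgraphs of $\Lambda$. It is a non-positively curved cube complex with fundamental group $A$, and $A_J$ is carried by a subcomplex $X_J$. The edges in any cover of $X$ are oriented and labeled by generators. Two edges labeled $s$ are dual to the same hyperplane if and only if their initial vertices are joined by a path with labels in $\lk(s)$. Each hyperplane $h$ defines a cocycle $[h]$, which counts crossings of $h$ with sign.
\end{define}

\begin{define}\label{Def:Walls}
A \emph{wall system} in $M$ is a finite collection $\WW$ of connected, properly embedded, co-oriented surfaces, called \emph{walls}. Let $\Lambda(\WW)$ be the graph with a vertex for each wall and an edge for each pair of intersecting walls. Choose product neighborhoods of the walls, so thin that disjoint walls have disjoint neighborhoods. Each neighborhood defines a map $M \to S^1$ that is constant outside it, and these are the coordinates of a map $M \to X(\Lambda(\WW))$. We call $\WW$ \emph{faithful} if this map is $\pi_1$--injective.
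\end{define}

\begin{lem}\label{Lem:Walls}
The following wall systems are faithful:
\begin{enumerate}[$(1)$]
\item the components of the preimages of the hyperplanes, under a $\pi_1$--injective map $M \to X(\Lambda)$ that is transverse to the hyperplanes;
\item the elevations of the walls of a faithful system to a finite cover;
\item any wall system that contains a faithful one.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2), send each new wall to the generator that it came from. Intersecting walls are sent to commuting generators. In (3), send the additional walls to the identity. In each case we get a homomorphism of right-angled Artin groups, whose composition with the homomorphism defined by the new system is injective by hypothesis.
\end{proof}

We refer to Gabai \cite{Gabai} for sutured manifolds. Recall that a sutured manifold is \emph{taut} if it is irreducible and the surfaces $R_\pm$ are incompressible and Thurston norm minimizing. Boundary tori of the ambient manifold that miss the cutting surface are regarded as toral sutures.

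\begin{define}\label{Def:Guts}
A non-empty, properly embedded, co-oriented surface $\Sigma \subset N$ is \emph{taut} if cutting along $\Sigma$ gives a taut sutured manifold. Its dual class is denoted $[\Sigma] \in H^1(N;\Z)$. The cut manifold can be decomposed along product annuli and product disks into products, together with non-product pieces that contain no essential product annuli or disks. The union $\GG \subset N$ of the non-product pieces is called a choice of \emph{guts} for $\Sigma$.
\end{define}

Every component of $\GG$ is taut and $\pi_1$--injective in $N$. Its fundamental group is non-trivial, because a taut sutured ball is a product. If $\GG$ is empty, then $[\Sigma]$ is a fibered class.

The next proposition is the inductive step in the proof of Agol's fibering criterion \cite[Sections 3--5]{Agol:RFRS}. A detailed account is given by Friedl and Kitayama \cite{FK}.

\begin{prop}[Agol]\label{Prop:Agol}
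There is a homeomorphism invariant $c$ of connected taut sutured manifolds, taking values in a well-ordered set, with the following property. Let $\Sigma \subset N$ be a taut surface with guts $\GG$, and let $\psi \in H^1(N;\Z)$. Then there are integers $k, l \geq 1$ and a taut surface $\Sigma'$ with $[\Sigma'] = k[\Sigma] + l\psi$, with guts $\GG'$, such that for every component $G'$ of $\GG'$:
\begin{itemize}
\item $\psi$ vanishes on $G'$;
\item $G'$ is isotopic into a component $G$ of $\GG$;
\item either $c(G') < c(G)$, or $G'$ is isotopic to the sutured manifold $G$. \qed
\end{itemize}
\end{prop}

In those references, $\Sigma'$ is obtained by decomposing $\GG$ along a surface dual to $\psi$, extending that surface across the products, and spinning it around $\Sigma$. No decomposition is needed in a component where $\psi$ vanishes. The RFRS hypothesis plays no role in this step. It is used only to supply classes $\psi$, and we will supply them differently.

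\begin{lem}\label{Lem:Controlled}
Let $\cdots \to N_2 \to N_1 \to N_0$ be a tower of finite covers, and let $L_i \subset H^1(N_i;\Z)$ be subgroups. Let $\Sigma \subset N_0$ be a taut surface with $[\Sigma] \in L_0$. Assume the following.
\begin{enumerate}[$(1)$]
\item Classes in $L_i$ pull back to classes in $L_{i+1}$.
\item If $L_i$ vanishes on a loop in $N_i$, then every path-lift of this loop to $N_{i+1}$ is closed.
\item For every loop $x \subset N_0 \smallsetminus \Sigma$ that is non-trivial in $\pi_1(N_0)$, there is an $i$ such that $L_i$ does not vanish on any lift of $x$ to $N_i$.
\end{enumerate}
Then some $L_i$ contains a fibered class.
\end{lem}

\begin{proof}
Suppose we have a taut surface in $N_i$ whose class lies in $L_i$. Apply Proposition~\ref{Prop:Agol} to each member of a finite generating set of $L_i$ in turn. This gives a taut surface, still with class in $L_i$, such that $L_i$ vanishes on its guts. By (2), every elevation of a component of the guts to $N_{i+1}$ is a lift. Hence the complement of the preimage of our surface decomposes along product annuli and disks into products and copies of the old guts. It follows that the preimage is taut \cite[Lemma 3.12]{Gabai}, and we take these copies as its guts. By (1), its class lies in $L_{i+1}$.

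Begin with $\Sigma$ and repeat this procedure. If the guts ever become empty, we are done. Otherwise, every stage has a finite, non-empty set of guts components, each of which has a parent at the previous stage. K\"onig's lemma gives an infinite line of descent. Along this line $c$ never increases, so it is eventually constant. From that point on, each component is a lift of its parent, or is isotopic to it.

Choose a homotopically non-trivial loop in a component beyond that point, and let $x$ be its projection to $N_0$. Then $x$ is homotopic into $N_0 \smallsetminus \Sigma$, and for every large $i$ it has a lift to $N_i$ on which $L_i$ vanishes. By (1), the same is true for every $i$. This contradicts (3).
\end{proof}

\section{A tower of covers with involutions}\label{Sec:Tower}

In this section we construct covers of a Salvetti complex. Their pullbacks will form the tower needed in Lemma~\ref{Lem:Controlled}. Throughout, $\Lambda$ is a finite graph with two distinguished vertices $e$ and $f$, which are not adjacent and have no common neighbor. Thus
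\begin{equation}\label{Eqn:Link}
\text{for every vertex $s$, the set $\lk(s)$ omits $e$ or omits $f$.}
\end{equation}

\begin{define}
Let $Y \to X(\Lambda)$ be a finite cover, not necessarily connected, with a deck involution $g$. We call $(Y,g)$ \emph{admissible} if, for every vertex $y$, every edge path from $y$ to $gy$ uses both of the labels $e$ and $f$. In particular, $g$ acts freely. For a hyperplane $h$ of $Y$, we define the anti-invariant cocycle
\[
\psi_h = [h] - [gh].
\]
\end{define}

\begin{lem}\label{Lem:OneOfTwo}
Let $(Y,g)$ be admissible, and let $x$ be an edge path in $Y$ that uses neither $e$ nor $f$. If $x$ crosses a hyperplane $h$, then it does not cross $gh$.
\end{lem}

\begin{proof}
Suppose that $x$ contains an edge dual to $h$ with initial vertex $y$, and an edge dual to $gh$ with initial vertex $y'$. Let $s$ be their common label. Then $y$ is joined to $y'$ along $x$, and $y'$ is joined to $gy$ by a path with labels in $\lk(s)$. By \eqref{Eqn:Link}, the resulting path from $y$ to $gy$ omits $e$ or omits $f$, a contradiction.
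\end{proof}

To start the tower, let $Q = \Z/4 \times \Z/2$, and define $q \from A(\Lambda) \to Q$ by
\[
q(e) = (2,1), \qquad q(f) = (1,1), \qquad q(s) = 0 \ \text{ for all other generators } s.
\]
This map is onto. Let $X_0 \to X(\Lambda)$ be the corresponding regular cover, and let $g$ be the deck transformation $(0,1)$. Since $(0,1)$ is a multiple of neither $q(e)$ nor $q(f)$, the pair $(X_0, g)$ is admissible.

Now suppose that $(X_i, g)$ is admissible. Choose hyperplanes $h_1, \ldots, h_m$ representing the $g$--orbits, and let $\Psi = (\psi_{h_1}, \ldots, \psi_{h_m})$, reduced modulo $3$. Let $X_{i+1} \to X_i$ be the principal $(\Z/3)^m$--bundle defined by $\Psi$. That is, its vertices are pairs $(y,a)$ with $a \in (\Z/3)^m$, and an edge $d$ from $y$ to $y'$ lifts to an edge from $(y,a)$ to $(y', a + \Psi(d))$. Since $\Psi(gd) = -\Psi(d)$, the formula
\[
g(y,a) = (gy, -a)
\]
lifts $g$ to a deck involution of $X_{i+1} \to X(\Lambda)$. Projecting paths to $X_i$ shows that $(X_{i+1}, g)$ is admissible.

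The point of this tower is that paths take longer and longer to return to a hyperplane.

\begin{thm}\label{Thm:Tower}
Let $x$ be an edge path in $X_i$, labeled by a reduced word that uses neither $e$ nor $f$. If $x$ has at most $i+1$ edges, then these edges are dual to distinct hyperplanes. Consequently, $\psi_h(x) = \pm 1$ for every hyperplane $h$ crossed by $x$.
\end{thm}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{Lem:OneOfTwo}. We prove the first by induction on $i$, the case $i=0$ being trivial.

Assume the statement for $X_i$, and let $x$ be a counterexample in $X_{i+1}$. By projecting its subpaths to $X_i$, we see that $x$ has exactly $i+2$ edges, and that its first and last edges are dual to the same hyperplane. Let $s$ be their label, and let $y, y'$ be their initial vertices, with respect to the orientation of edges given by the labels. Let $\sigma$ be the subpath of $x$ from $y$ to $y'$. Let $\omega$ be a path from $y'$ to $y$ with labels in $\lk(s)$. Then $\sigma\omega$ is a closed path in $X_{i+1}$.

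We choose an edge $d$ of $\sigma$, according to two cases.

\textbf{Case 1:} The first and last edges of $x$ are traversed in the same direction. Then $\sigma$ has $i+1$ edges, and contains exactly one of those two. Call it $d$.

\textbf{Case 2:} They are traversed in opposite directions. Since the label of $x$ is reduced, one of the $i$ middle edges of $x$ has a label outside $\lk(s) \cup \{s\}$. Call it $d$. Every edge of $\sigma$ with the same label as $d$ is one of the middle edges.

Now project to $X_i$, and let $h$ be the hyperplane dual to the image of $d$. In either case, the inductive hypothesis implies that the image of $\sigma$ crosses $h$ exactly once. By Lemma~\ref{Lem:OneOfTwo}, it does not cross $gh$. The label of $d$ is not in $\lk(s)$, so the image of $\omega$ crosses neither $h$ nor $gh$. Therefore $\psi_h$ takes the value $\pm 1$ on the image of $\sigma\omega$. But this loop has a closed lift to $X_{i+1}$, so that value is divisible by $3$. This is a contradiction.
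\end{proof}

\section{Separability}\label{Sec:Separability}

The purpose of this section is to prove Proposition~\ref{Prop:NoCommonWall}, which produces surfaces satisfying hypothesis (a) of Theorem~\ref{Thm:Criterion}.

A subset $Z$ of a group $A$ is \emph{separable} if, for each $\gamma \notin Z$, there is a finite-index normal subgroup $A'$ with $\gamma \notin A'Z$. Finite unions and translates of separable sets are separable. The following is a special case of a theorem of Shepherd on triple cosets \cite{Shepherd}. We include the short proof, which uses the canonical completion of Haglund and Wise \cite{HW}.

\begin{lem}\label{Lem:Triple}
A product $A_{J_1} A_{J_2} A_{J_3}$ of standard subgroups is separable in $A = A(\Lambda)$.
\end{lem}

\begin{proof}
Let $\gamma \in A$, and let $Y$ be a finite convex subcomplex of the universal cover $\widetilde X$ containing the vertices $1$ and $\gamma$. Let each generator $s$ act on the vertices of $Y$ by cyclically shifting each maximal segment of $s$--edges in $Y$. If $s$ and $t$ are adjacent, then $Y$ meets each $(s,t)$--plane in a rectangle, so these permutations commute. Thus $A$ acts on the right on a finite set. A geodesic from $1$ to $\gamma$ lies in $Y$, so the element $\gamma$ sends the vertex $1$ to the vertex $\gamma$.

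Suppose that some element $a_1 a_2 a_3$, with $a_j \in A_{J_j}$, induces the same permutation as $\gamma$. A letter $s^{\pm 1}$ moves vertices only along $s$--edges. Hence following the vertex $1$ gives a path from $1$ to $\gamma$, made of three subpaths with labels in $J_1$, $J_2$, and $J_3$. Thus $\gamma \in A_{J_1} A_{J_2} A_{J_3}$.
\end{proof}

\begin{define}
A subgroup of $A(\Lambda)$ is \emph{deficient} if it is conjugate into a proper standard subgroup. An embedding $\Gamma \hookrightarrow A(\Lambda)$ is \emph{irreducible} if $\Lambda$ has at least two vertices, $\Lambda$ is not a join, and the image of $\Gamma$ is not deficient.
\end{define}

The next lemma is a form of the well-known fact that irreducible subgroups contain rank one elements; compare \cite[Section 6]{MO}.

\begin{lem}\label{Lem:Long}
Let $\Gamma \hookrightarrow A(\Lambda)$ be an irreducible embedding of a finitely generated group. For every $k$, there is an element of $\Gamma$ that is not a product of $k$ elements of proper standard subgroups.
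\end{lem}

\begin{proof}
For each vertex $s$, the group $A(\Lambda)$ is an HNN extension of $A_{\Lambda \smallsetminus s}$ with stable letter $s$. Since $\Gamma$ is finitely generated and not deficient, it contains an element acting hyperbolically on the Bass--Serre tree. If a group acts on finitely many trees, with a hyperbolic element for each, then one element is hyperbolic on all of them; this is a special case of the main theorem of Clay and Uyanik \cite{CU}. Write such an element of $\Gamma$ as $u w u^{-1}$, where $w$ is cyclically reduced. Then $w$ contains every generator or its inverse, and every power $w^n$ is a reduced word.

Set $k' = k + 2|u|$. Since $\Lambda$ is not a join, its complementary graph is connected. Choose a walk $s_1, \ldots, s_n$ in the complementary graph that consists of $k'$ consecutive rounds, each visiting every vertex. In the $j$-th copy of $w$ in $w^n$, choose an occurrence of $s_j^{\pm 1}$, and let $h_j$ be the dual hyperplane in $\widetilde X$. Consecutive hyperplanes are disjoint, because their labels do not commute. Hence each $h_j$ separates $h_{j-1}$ from $h_{j+1}$, and every path from $1$ to $w^n$ crosses $h_1, \ldots, h_n$ in order. If such a path is cut into $k'$ pieces, then some piece contains an entire round, so it uses every label. Thus $w^n$ is not a product of $k'$ elements of proper standard subgroups. Each letter of $u$ lies in a proper standard subgroup, so $u w^n u^{-1}$ is the required element.
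\end{proof}

\begin{prop}\label{Prop:NoCommonWall}
Let $\pi_1(M) \hookrightarrow A(\Lambda)$ be an irreducible embedding. Let $S, S' \subset M$ be closed, connected, embedded surfaces, either equal or disjoint, whose fundamental groups have deficient images. Then there is a finite regular cover of $M$ with a faithful wall system, containing disjoint elevations $S_1$ of $S$ and $S_2$ of $S'$, such that no wall meets both $S_1$ and $S_2$.
\end{prop}

\begin{proof}
Write $\Gamma = \pi_1(M)$ and realize the embedding by a map $F \from M \to X(\Lambda)$. After a homotopy, we have $F(S) \subset X_J$ and $F(S') \subset X_{J'}$ for proper vertex sets $J$ and $J'$. We make $F$ transverse to the hyperplanes by a small homotopy that keeps each point in its open cell. By Lemma~\ref{Lem:Walls}, this gives faithful wall systems in $M$ and in all its finite covers.

Choose elevations $\widetilde S$ and $\widetilde S'$ to the universal cover of $M$, equal if $S = S'$. The equivariant lift of $F$ sends them into translates $a \widetilde X_J$ and $b \widetilde X_{J'}$, whose vertex sets are the cosets $aA_J$ and $bA_{J'}$. Suppose that an elevation of a wall meets both $\widetilde S$ and $\gamma \widetilde S'$, where $\gamma \in \Gamma$. Then a single hyperplane, with label $r$ say, is dual to an edge of $a \widetilde X_J$ and to an edge of $\gamma b \widetilde X_{J'}$. The initial vertices of these edges differ by an element of $A_{\lk(r)}$. Hence $\gamma$ belongs to
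\[
Z = \bigcup_{r} \, a \, A_J \, A_{\lk(r)} \, A_{J'} \, b^{-1}.
\]
If $S = S'$, we take $J = J'$ and $a = b$, so that $Z$ also contains the stabilizer of $\widetilde S$.

By Lemma~\ref{Lem:Long} with $k = 3 + |a| + |b|$, there is an element $\gamma \in \Gamma \smallsetminus Z$. By Lemma~\ref{Lem:Triple}, there is a finite-index normal subgroup $\Gamma' \lhd \Gamma$ such that $\Gamma' \gamma$ is disjoint from $Z$. In the corresponding cover, let $S_1$ and $S_2$ be the images of $\widetilde S$ and $\gamma \widetilde S'$. If they coincided, or if some wall met both, then some element of $\Gamma' \gamma$ would lie in $Z$.
\end{proof}

\section{Manifolds with essential tori}\label{Sec:Tori}

We now assemble the results of Sections~\ref{Sec:Background} and~\ref{Sec:Tower} to prove the criterion. Combining it with Proposition~\ref{Prop:NoCommonWall} will give Theorem~\ref{Thm:Toroidal}.

\begin{proof}[Proof of Theorem~\ref{Thm:Criterion}]
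Co-orient $S_1$ and $S_2$, and add them to the wall system. Let $\Lambda$ be the graph of the enlarged system, with the vertices $e$ and $f$ corresponding to $S_1$ and $S_2$. By (a), these non-adjacent vertices have no common neighbor. Thus Section~\ref{Sec:Tower} provides covers $(X_i, g)$ of $X(\Lambda)$. By Lemma~\ref{Lem:Walls}, the map $M \to X(\Lambda)$ is $\pi_1$--injective. Since $V$ is connected, $\pi_1(M)$ surjects onto the free group on $e$ and $f$. In particular, it surjects onto $Q$ and is not virtually solvable.

Let $N_0 \to M$ be the pullback of $X_0$. This is a connected cover of degree $8$, with a deck involution $g$. Suppose that we have built a connected cover $N_i \to M$ with a deck involution $g$ and an equivariant map $N_i \to X_i$. The pullback of $X_{i+1}$ to $N_i$ is a principal $(\Z/3)^m$--bundle, so its number of components is a power of $3$. The involution $g$ permutes these components, hence preserves one of them. Call it $N_{i+1}$. Let $L_i \subset H^1(N_i;\Z)$ be the group of anti-invariant classes.

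Next, we find a taut surface. Let $\Sigma \subset N_0$ be the preimage of $S_1 \cup S_2$. It cuts $N_0$ into eight copies of $V$, indexed by $Q$. Call a copy \emph{even} or \emph{odd} according to the second coordinate of its index. Crossing any component of $\Sigma$ changes the parity. We give $\Sigma$ a new co-orientation: lifts of $S_1$ point from even copies to odd ones, and lifts of $S_2$ point from odd copies to even ones. Then each copy of $V$ carries the sutured structure in (b) or its reverse, so $\Sigma$ is taut. Since $g = (0,1)$ exchanges the parities, it reverses the co-orientation. Thus $[\Sigma] \in L_0$.

We check the three hypotheses of Lemma~\ref{Lem:Controlled}. Hypothesis (1) holds because the covering maps are equivariant. Hypothesis (2) holds because the cover $N_{i+1} \to N_i$ is defined by the pullbacks of the cocycles $\psi_h$, which lie in $L_i$. For (3), let $x \subset N_0 \smallsetminus \Sigma$ be a homotopically non-trivial loop. Its image in $X_0$ is homotopic to a closed edge path, labeled by a non-empty reduced word that uses neither $e$ nor $f$. Let $i$ be the length of this word. A lift of $x$ to $N_i$ maps to a loop in $X_i$ homotopic to a closed edge path with the same label. By Theorem~\ref{Thm:Tower}, some $\psi_h$ is nonzero on that path. Thus $L_i$ does not vanish on the lift.

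By Lemma~\ref{Lem:Controlled}, some $N_i$ has an anti-invariant fibered class. By Lemma~\ref{Lem:Semi}, the quotient $N_i / \langle g \rangle$ is semi-fibered. It covers $M$ with degree $4$ times a power of $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Toroidal}]
The hypotheses pass to finite covers, so we may replace $M$ by a finite cover at will. By \cite{Liu:Graph, PW:Graph, PW:Mixed}, we may assume that $\pi_1(M)$ embeds in a right-angled Artin group.

Consider the Bass--Serre tree dual to one JSJ torus. All of its vertices have valence at least $2$. Since $M$ is not covered by a torus bundle, some vertex has valence at least $3$. The torus group is separable \cite{LN}, so there is a finite cover whose quotient graph has these same two properties. That graph has first Betti number at least $2$. Thus we may assume that $M$ contains disjoint incompressible tori $T$ and $T'$ whose union has connected complement.

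Choose an embedding $\Gamma = \pi_1(M) \hookrightarrow A(\Lambda)$ such that $\Lambda$ has as few vertices as possible. We claim that it is irreducible. Since $\Gamma$ is not cyclic, $\Lambda$ has at least two vertices. By minimality, $\Gamma$ is not deficient. If $\Lambda$ were a join, then minimality would imply that both projections to the direct factors have non-trivial kernel in $\Gamma$. Then $\Gamma$ would have a normal subgroup that is a direct product of two infinite groups. This is impossible, because $\Gamma$ is acylindrically hyperbolic \cite{MO}, this property passes to infinite normal subgroups, and no product of two infinite groups has it \cite{Osin}.

Next, we claim that every subgroup $H \cong \Z^2$ of $A(\Lambda)$ is deficient. Conjugate $H$ so that it contains a non-trivial cyclically reduced element $w$. Let $J$ be the set of letters in $w$, and $J^\perp$ the set of vertices adjacent to all of $J$. By Servatius' centralizer theorem \cite{Servatius}, we have $H \subset A_{J \cup J^\perp}$. If this subgroup is not proper, then $J^\perp = \emptyset$, because $\Lambda$ is not a join. But then $w$ involves every generator, and the same theorem says that its centralizer is cyclic. This proves the claim.

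Apply Proposition~\ref{Prop:NoCommonWall} to $T$ and $T'$. We obtain a cover containing tori $S_1$ and $S_2$ that satisfy hypothesis (a) of Theorem~\ref{Thm:Criterion}. There is a loop in $M$ that crosses $T$ once and misses $T'$. A suitable elevation of it has nonzero intersection number with $S_1$ and misses $S_2$, and the same holds with the roles reversed. Thus $[S_1]$ and $[S_2]$ are linearly independent, so $V$ is connected. Finally, $V$ is irreducible and $R_\pm$ consist of incompressible tori, so $V$ is taut. Theorem~\ref{Thm:Criterion} completes the proof.
\end{proof}

\section{Hyperbolic manifolds}\label{Sec:Hyperbolic}

In a hyperbolic manifold, the surfaces $S_1$ and $S_2$ must have negative Euler characteristic, and tautness is no longer automatic. We prove Theorem~\ref{Thm:Main} in three steps.

\begin{enumerate}[Step 1.]
\item Find a cover with an irreducible embedding, containing a closed quasi-Fuchsian surface whose group is deficient. See Lemma~\ref{Lem:Cubulate}.
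\smallskip
\item Use Proposition~\ref{Prop:NoCommonWall} to find two elevations of this surface that are not joined by a wall.
\smallskip
\item Pass to a cover where both surfaces lift and their complement is taut. See Lemma~\ref{Lem:Taut}.
\end{enumerate}

We will use the separability of finitely generated subgroups of $\pi_1(M)$ \cite{Agol:Haken, Wise} in the form given by Scott \cite{Scott}: every compact subset of the corresponding cover embeds in an intermediate finite cover.

\begin{lem}\label{Lem:Cubulate}
Every hyperbolic manifold $M$ has a finite cover $M_1$, with an irreducible embedding $\pi_1(M_1) \hookrightarrow A(\Lambda)$ and a closed, two-sided, embedded quasi-Fuchsian surface $S \subset M_1$, such that $\pi_1(S)$ is deficient.
\end{lem}

\begin{proof}
The group $\pi_1(M)$ acts freely and cocompactly on a CAT(0) cube complex $\widetilde Y$, dual to a finite collection of immersed quasi-Fuchsian surfaces. This is due to Kahn--Markovic and Bergeron--Wise \cite{KM, BW} in the closed case, and Cooper--Futer \cite{CF} in the cusped case. In both cases, the collection can be taken to include a closed surface. The action is virtually special \cite{Agol:Haken, GM, Reyes}. By \cite{HW}, a finite-index subgroup $\Gamma$ embeds in some $A(\Lambda)$, and $\widetilde Y$ embeds equivariantly as a convex subcomplex of $\widetilde X(\Lambda)$ in which every label occurs.

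The $\Gamma$--stabilizer of a hyperplane labeled $s$ is conjugate into $A_{\lk(s)}$. Thus $\Gamma$ contains a deficient quasi-Fuchsian subgroup that is the group of a closed orientable surface. By separability, after replacing $\Gamma$ with a finite-index subgroup, this surface embeds in the cover $M_1$ corresponding to $\Gamma$.

It remains to check irreducibility. Given a label $s$, choose a hyperplane of $\widetilde Y$ with that label, and a loxodromic $\gamma \in \Gamma$ whose fixed points are separated by the corresponding limit circle. The number of occurrences of $s^{\pm 1}$ in a reduced word for $\gamma^n$ is unbounded as $n \to \infty$. It follows that $\Gamma$ is not deficient. If $\Lambda$ were a join, then $\widetilde X(\Lambda)$ would be a product, and so would its convex subcomplex $\widetilde Y$. By what we have just shown, both factors of $\widetilde Y$ would be unbounded. This is impossible for a space quasi-isometric to a non-elementary relatively hyperbolic group.
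\end{proof}

The next lemma combines separability with the area argument behind Thurston's bounded diameter lemma.

\begin{lem}\label{Lem:Taut}
Let $M$ be hyperbolic, and let $S_1, S_2 \subset M$ be disjoint, closed, connected, two-sided quasi-Fuchsian surfaces of the same genus. Then there is a finite cover $M'$ containing lifts of $S_1$ and $S_2$ that satisfy hypothesis $(b)$ of Theorem~\ref{Thm:Criterion}.
\end{lem}

\begin{proof}
We first build an infinite cover. The surface $S_j$ lifts to $\Hth / \pi_1(S_j)$, where it separates the two ends. Choose two of the resulting four ends, and an open set in each of the corresponding components of the domains of discontinuity. Fixed point pairs of loxodromic elements are dense, so there is a loxodromic in $\pi_1(M)$ with one fixed point in each open set. A high power of it maps the outside of a small half-space about its repelling point onto the inside of a small half-space about its attracting point. These half-spaces can be taken to embed in the chosen ends, away from $S_1$ and $S_2$. Remove them, and glue their boundary planes by this isometry.

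Perform this operation three times, using six half-spaces with disjoint closures, so that all four ends are joined together. By the Klein--Maskit combination theorems \cite[Chapter VII]{Maskit}, the result is a cover $M_K = \Hth / K$, where
\[
K \cong \pi_1(S_1) * \pi_1(S_2) * \Z * \Z
\]
contains no parabolics. By construction, $S_1 \cup S_2$ has connected complement in $M_K$. Choose loops $\lambda_1, \lambda_2 \subset M_K$ with a common basepoint, such that $\lambda_j$ crosses $S_j$ once and misses the other surface. Let $C = S_1 \cup S_2 \cup \lambda_1 \cup \lambda_2$.

Set $x = -\chi(S_1) = -\chi(S_2)$. Choose $\epsilon > 0$ such that every closed geodesic in $M$ is longer than $2\epsilon$. Since $K$ has no parabolics, every loop of length at most $2\epsilon$ in $M_K$ is null-homotopic. Let $U \subset M_K$ be the closed neighborhood of $C$ of radius
\[
R = 8x/\epsilon + 4\epsilon.
\]
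By separability, $U$ embeds in a finite cover $M' \to M$. We identify $U$ with its image, which is the $R$--neighborhood of $C$ in $M'$. Because of the loops $\lambda_j$, the manifold $V$ obtained by cutting $M'$ along $S_1 \cup S_2$ is connected.

\begin{claim}\label{Claim:Small}
Let $T \subset M'$ be a closed, connected, orientable, incompressible surface with $0 < -\chi(T) \leq 2x$. Then the inclusion of $T$ is homotopic either to a map that misses $C$, or to a covering map onto $S_1$ or $S_2$.
\end{claim}

Homotope the inclusion to a simplicial hyperbolic surface $j \from T \to M'$; see \cite{Canary}. Thus $j$ is $1$--Lipschitz for a hyperbolic cone metric on $T$ with cone angles at least $2\pi$, whose area is at most $4\pi x$. If $j(T)$ misses $C$, we are done, so suppose that $j(p) \in C$.

Let $p' \in T$ be within distance $R - 2\epsilon$ of $p$. A loop at $p'$ of length at most $2\epsilon$ maps into $U$, so it is null-homotopic in $M'$, hence in $T$. Therefore the $\epsilon$--disk about $p'$ is embedded, and has area at least $\pi \epsilon^2$. If some point of $T$ were at distance exactly $R - 2\epsilon$ from $p$, then a shortest path to it would contain the centers of more than $4x/\epsilon^2$ disjoint disks of this kind. This would violate the area bound. Hence $j(T) \subset U$, and $\pi_1(T)$ is conjugate into $K$. By the Kurosh subgroup theorem, it is conjugate into $\pi_1(S_1)$ or $\pi_1(S_2)$. A $\pi_1$--injective map between closed aspherical surfaces is homotopic to a covering, so the claim follows.

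\smallskip

We can now prove that $V$ is taut. It is irreducible, and $R_\pm$ are incompressible. The surfaces $R_+$ and $R_-$ are homologous and have the same Euler characteristic $-2x$. Suppose, for a contradiction, that their class is represented by a surface $T \subset V$ of smaller Thurston complexity. The curves of $\bdy T$ are null-homologous in total on each boundary torus, so we may cap them off with annuli. We then compress, and discard spheres and tori, which are trivial or boundary-parallel. Thus we may assume that every component of $T$ satisfies the hypotheses of Claim~\ref{Claim:Small}, and that $-\chi(T) < 2x$.

Let $M'' \to M'$ be the double cover dual to $S_1 \cup S_2$ modulo $2$. It consists of two copies of $V$, glued along lifts $P_1, P_2$ of $S_1$ and lifts $P_3, P_4$ of $S_2$. Place $T$ in the first copy, and co-orient every $P_i$ out of that copy. Then
\[
[T] = [P_1] + [P_2] \in H^1(M'';\Z).
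\]
Lift the homotopies of Claim~\ref{Claim:Small} to $M''$. Each component of $T$ is moved either off the preimage of $C$, or onto one of the $P_i$ by a covering map. Let $n_i$ be the total signed degree over $P_i$. Then
\[
\big( |n_1| + |n_2| + |n_3| + |n_4| \big) \, x \leq -\chi(T) < 2x.
\]
For any $i \neq i'$, the preimage of $\lambda_1 \cup \lambda_2$ contains a loop that leaves the first copy of $V$ through $P_i$, returns through $P_{i'}$, and has no other crossings. Evaluating $[T]$ on these loops shows that
\[
(n_1, n_2, n_3, n_4) = (1+t,\, 1+t,\, t,\, t)
\]
for some integer $t$. But then $\sum |n_i| = 2|1+t| + 2|t| \geq 2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $M_1$ and $S$ be as in Lemma~\ref{Lem:Cubulate}. Apply Proposition~\ref{Prop:NoCommonWall} with $S' = S$. This gives a regular cover $M_2 \to M_1$ with a faithful wall system, and disjoint elevations $S_1, S_2$ of $S$ such that no wall meets both. Since the cover is regular, $S_1$ and $S_2$ have the same genus.

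By Lemma~\ref{Lem:Taut}, there is a finite cover $M_3 \to M_2$ containing lifts of $S_1$ and $S_2$ that satisfy hypothesis (b) of Theorem~\ref{Thm:Criterion}. By Lemma~\ref{Lem:Walls}, the elevations of the walls form a faithful wall system in $M_3$. None of them meets both lifts, because its projection would meet both $S_1$ and $S_2$. Thus hypothesis (a) holds as well, and $M_3$ has a semi-fibered finite cover.
\end{proof}

Finally, we note that Seifert fibered and Sol manifolds cannot simply be added to Theorem~\ref{Thm:Toroidal}. Let $M$ be a finite cover of the product of a closed hyperbolic surface with a circle. A surjection from $\pi_1(M)$ to the infinite dihedral group must kill the center, so its kernel is neither virtually abelian nor a hyperbolic surface group. Similarly, finite covers of an Anosov torus bundle are again Anosov torus bundles, whose groups have no infinite dihedral quotient. Our argument does not decide which closed graph manifolds without a non-positively curved metric are virtually semi-fibered.

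\end{document}
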